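\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Root systems and symplectic surfaces]{Root Systems and the Quantum Cohomology of Symplectic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\red}{\mathrm{red}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
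\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{abstract}
Bryan and Gholampour expressed the quantum product of an ADE resolution as a sum over positive roots. We extend their formula to every quasi-projective holomorphic symplectic surface, with no condition on its curves. The main step is local and holds on any complex symplectic surface. It computes the contribution of an arbitrary singular, reducible, non-reduced cycle to the reduced genus zero Gromov-Witten invariant from Euler characteristics of moduli spaces of stable sheaves. We show that these Euler characteristics are non-negative, and are non-zero exactly on the positive roots of a root system of Kac-Moody type. Summing over a linear system on a K3 surface gives a geometric proof of the Yau-Zaslow formula in all classes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Overview.}
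Let $Y$ be the minimal resolution of $\C^2/G$, where $G\subset SU(2)$ is finite. Bryan and Gholampour \cite[Theorem~1]{BG} computed the $\C^*$-equivariant quantum product of $Y$. With its classical part separated, their formula reads
\begin{equation}\label{eq:BG}
v\star w=v\cup w+2t\sum_{\beta\in R^+}(v\cdot\beta)(w\cdot\beta)\frac{q^\beta}{1-q^\beta}\,\beta ,
\end{equation}
where $R$ is the ADE root system spanned by the exceptional curves.

The surface $Y$ carries a holomorphic symplectic form. Its compact curves are smooth and transverse, and they span a negative definite lattice. In this paper we keep the symplectic form and drop every condition on the curves. The root system then acquires imaginary roots, and we determine the weights with which they enter.

\subsection{Results.}
A \emph{symplectic surface} is a two dimensional complex manifold $S$ with a nowhere vanishing holomorphic 2-form $\sigma$. It need not be compact, algebraic or K\"ahler. A \emph{cycle} is a non-zero effective divisor $\gamma=\sum b_iC_i$ with compact support. Its \emph{height} is $|\gamma|=\sum b_i$, and $d\mid\gamma$ means that $d$ divides every $b_i$. A \emph{rational curve} is an irreducible compact curve with normalization $\P^1$. By adjunction, a rational curve has $C^2=-2$ if it is smooth and $C^2\geq0$ otherwise.

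Consider the free abelian group on the rational curves of $S$, with the intersection form. The Weyl group $W$ is generated by the reflections
\[
s_E(\gamma)=\gamma+(\gamma\cdot E)E
\]
in the smooth rational curves $E$. A cycle in this group is \emph{fundamental} if it has connected support and meets each of its components non-negatively. The \emph{real roots} are the $W$-translates of smooth rational curves, and the \emph{imaginary roots} are the $W$-translates of fundamental cycles and their negatives. Let $R^+$ be the set of effective roots.

This is Kac's root system \cite{Kac2} for the graph with $C\cdot C'$ edges between $C$ and $C'$, and $p_a(C)$ loops at $C$. Plumbing copies of $T^*\P^1$ realizes any finite graph, so every symmetric Kac-Moody root system occurs on some $S$.

We call a coherent sheaf $F$ with compact one dimensional support \emph{stable} if $\chi(F)=1$ and $\chi(F')\leq0$ for every proper subsheaf $F'$. For sheaves with $\chi=1$ this is slope stability for any polarization. The stable sheaves with support cycle $\gamma$ form a projective scheme $M_\gamma$. We write
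\[
m_\gamma=e(M_\gamma)
\]
for its topological Euler characteristic.

Now let $Y$ be a quasi-projective symplectic surface. Let $T$ be an algebraic torus, possibly trivial, which acts on $Y$ and rescales $\sigma$. Put $\hbar=c_1^T(T_Y)\in H^2_T(\mathrm{pt})$. The reduced virtual classes define an operation on $H^*_T(Y,\Q)$, with coefficients in the Novikov ring:
\[
v*w=\sum_{A\neq0}q^A\,\ev_{3*}\left(\ev_1^*v\cup\ev_2^*w\cap[\Mbar_{0,3}(Y,A)]^{\red}\right).
\]
Rational curves in $Y$ are rigid, hence $T$-invariant. So each $\beta\in R^+$ defines a class $\beta\in H^2_T(Y)$ and a functional $v\cdot\beta=\int_\beta v$. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every quasi-projective symplectic surface $Y$ and all $v,w\in H_T^*(Y,\Q)$,
\[
v*w=\sum_{\beta\in R^+}m_\beta\,(v\cdot\beta)(w\cdot\beta)\frac{q^\beta}{1-q^\beta}\,\beta ,
\]
and the equivariant quantum product is $v\star w=v\cup w+\hbar\,v*w$. Each $m_\beta$ is a positive integer, equal to $1$ if $\beta$ is real.
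\end{theorem}

For an ADE resolution all roots are real and $\hbar=2t$, which gives \eqref{eq:BG}.

Theorem~\ref{thm:main} follows from two finer results, which need neither algebraicity nor a group action. The genus zero stable maps $f:\Sigma\to S$ with $f_*[\Sigma]=\gamma$ \emph{as a cycle} form a compact open and closed substack $K_\gamma$ of the space of unpointed stable maps. Let $N_\gamma$ be the degree of its reduced virtual class.

\begin{theorem}\label{thm:local}
For every cycle $\gamma$ on every symplectic surface,
\[
N_\gamma=\sum_{d\mid\gamma}\frac{1}{d^3}\,m_{\gamma/d}\qquad\text{and}\qquad m_\gamma\geq0 .
\]
\end{theorem}

\begin{theorem}\label{thm:roots}
On every symplectic surface, $m_\gamma>0$ if and only if $\gamma\in R^+$. Positive roots in the same $W$-orbit have the same value of $m$, and $m_\gamma=1$ for real roots.
\end{theorem}

In this generality the weights cannot be read off from the root system. A nodal and a cuspidal rational curve with $C^2=0$ span the same root system, but $M_C\cong C$, so $m_C$ is $1$ for the first and $2$ for the second.

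Theorem~\ref{thm:local} is proved in section~\ref{sec:GW}, Theorem~\ref{thm:main} in section~\ref{sec:main}, and Theorem~\ref{thm:roots} in section~\ref{sec:roots}. Section~\ref{sec:examples} treats K3 surfaces and an explicit family with $\hbar\neq0$.

\subsection{Relationship to other work.}
Formula \eqref{eq:BG} was extended to higher genus by Maulik \cite{Maulik}, and to Springer resolutions by Braverman, Maulik and Okounkov \cite{BMO}. Recent work treats its mirror \cite{BMS}, its foldings \cite{Ma}, and the crepant resolution conjecture \cite{BM,LP}. These papers all start from a finite root system.

For a reduced irreducible curve on a K3 surface, Theorem~\ref{thm:local} is due to Fantechi, G\"ottsche and van Straten \cite{FGS}; see also \cite{Zhao}. Local contributions of ADE configurations and of nodal curves of genus one were computed in \cite{BG,BKL,BL}. The sum of the $N_\gamma$ over a complete linear system on a K3 surface is given by the Yau-Zaslow formula. This was proved for primitive classes in \cite{Beauville,BL}, and in general by Klemm, Maulik, Pandharipande and Scheidegger \cite{KMPS} using mirror symmetry and Noether-Lefschetz theory. See \cite{OP} for the global multiple cover formula in higher genus. Global formulas do not separate the contributions of individual cycles, and to our knowledge Theorem~\ref{thm:local} is new for general cycles even on K3 surfaces. It is a local analogue of Katz's conjecture for Calabi-Yau threefolds \cite{Katz}.

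The proof adapts several known ideas. Deforming a surface so that only chosen classes remain holomorphic is the method of \cite{BG,BKL}. Regluing a neighborhood of a curve along transverse discs, combined with an induction on multiplicities, is used by Pardon \cite{Pardon} for threefolds, following the strategy of Ionel and Parker \cite{IP}. We do not use their theorems; our cycles are usually not isolated in the space of cycles. Covering spaces were used for stable maps in \cite{BKL,BL}. For sheaves they were used by Toda \cite{Toda}, extending an argument of Beauville \cite{Beauville}.

\section{Gromov-Witten theory of a symplectic surface}\label{sec:GW}

In this section we prove Theorem~\ref{thm:local}. We show that $N_\gamma$ and $m_\gamma$ obey the same rules under two operations on a neighborhood of $\gamma$: passing to a cyclic cover, and deforming by regluing. These operations reduce every cycle to multiples of smooth rational curves.

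\subsection{Moduli spaces.}
Let $\cS\to B$ be a holomorphic submersion whose fibers $S_u$ are symplectic surfaces. The base may be a point. Let $\cD\to B$ be the relative Douady space \cite{Pourcin} of non-zero compact effective divisors. Locally over $\cD$, small transverse discs give a relatively ample line bundle on the universal divisor, which is therefore pulled back from a Hilbert scheme of a projective space. By base change from the algebraic case, the universal divisor has relative moduli spaces of stable sheaves \cite{Simpson} and of genus zero stable maps. In each degree they are proper over $\cD$.

A flat family $F$ of pure one dimensional sheaves on the fibers of $\cS$ is locally the cokernel of a square matrix $\phi$. The functions $\det\phi$ define a relative divisor $\Div F$ on which $F$ is scheme theoretically supported. If $f$ is a family of non-constant genus zero stable maps, then $R^1f_*\O=0$ on every fiber. So $f_*\O$ is a flat family of pure sheaves, and $f$ factors through $\Div f_*\O$. We impose the closed condition that $\Div$ equal the given divisor. This produces the moduli spaces $\cM$ of stable sheaves and $\cK$ of unpointed genus zero stable maps for the fibers of $\cS$, with proper maps
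\[
\cM\longrightarrow\cD\longleftarrow\cK .
\]

Call a cycle \emph{rational} if its support is connected and all its components are rational. The rational cycles form the image of $\cK$, a closed analytic subset of $\cD$. Its fibers over $B$ are discrete. Indeed, a moving rational cycle in $S_u$ would give a map $\P^1\times\Delta\to S_u$ of generic rank two, where $\Delta$ is a disc. Then $\sigma$ would pull back to a non-zero holomorphic 2-form on $\P^1\times\Delta$, and there is none.

Thus $K_\gamma$ is open, closed and compact. Its universal map factors through a projective thickening of $\gamma$, so it is an algebraic stack. We use virtual classes \cite{BF} only for these stacks and for proper families of them over a disc. After shrinking the disc, the universal map of such a family factors through a subspace which is projective over the disc. By relative GAGA the data are then algebraic over the principal ideal domain of holomorphic functions on a closed disc, so the algebraic theory applies. (For the analytic theory itself, see \cite{Siebert1}.)

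We recall the reduced class. Represent the virtual tangent complex of $K_\gamma$, which has rank $-1$, by vector bundles $V_0\to V_1$. The form $\sigma$ gives a surjection $V_1\to\O$, induced by
\[
H^1(f^*T_S)\cong H^1(f^*\Omega_S)\to H^1(\omega_\Sigma)=\C .
\]
Its kernel $V_1'$ contains the support of the Behrend-Fantechi cone \cite{KL}. The reduced class is the intersection of this cone with the zero section of $V_1'$. Since $c(V_1')=c(V_1)$, Siebert's formula \cite{Siebert2} gives
\begin{equation}\label{eq:Siebert}
[K_\gamma]^{\red}=\left\{c(V_1-V_0)\cap c_F(K_\gamma)\right\}_0 ,
\end{equation}
where $c_F$ is Fulton's canonical class, which depends only on the stack. The same formula computes the virtual class of any perfect obstruction theory of virtual dimension zero on $K_\gamma$ from its virtual tangent complex.

\subsection{Cyclic covers.}
Let $C\subset S$ be a reduced compact curve, and let $\Omega$ be a neighborhood which deformation retracts to $C$. A prime $p$ and a class $\xi\in H^1(C,\Z)$ determine a $\Z/p$-cover $\pi:\widetilde\Omega\to\Omega$, and $\widetilde\Omega$ is again a symplectic surface.

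\begin{lemma}\label{lem:cover}
For every cycle $\gamma$ supported in $C$,
\[
pN_\gamma=\sum_{\pi_*\gamma'=\gamma}N_{\gamma'},\qquad pm_\gamma=\sum_{\pi_*\gamma'=\gamma}m_{\gamma'} .
\]
\end{lemma}

\begin{proof}
A nodal curve of genus zero is simply connected. Hence $\coprod K_{\gamma'}\to K_\gamma$ is \'etale of degree $p$, compatibly with the obstruction theories. This proves the first identity.

Let $L_\theta$ be the flat line bundle with monodromy $e^{i\theta\xi}$. Tensoring with $L_\theta$ preserves $\chi$, so it defines a circle action on $M_\gamma$. Put $L=L_{2\pi/p}$. The automorphism $\otimes L$ has finite order and is homotopic to the identity. By the Lefschetz formula, its fixed locus has Euler characteristic $m_\gamma$.

If $F$ is stable and $F\otimes L\cong F$, we can rescale the isomorphism so that its $p$th power is the identity. Then $F$ is a module over $\pi_*\O=\bigoplus_{j=0}^{p-1}L^j$. So $F=\pi_*F'$, and $F'$ is stable because $\pi_*$ is exact and preserves $\chi$.

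Conversely, let $F'$ be stable, and let $G\subset\pi_*F'$ have $\chi(G)\geq1$. Then $\pi^*G$ has $\chi\geq p$ and lies in the direct sum of the $p$ translates of $F'$. Filtering by the summands shows that it is the whole sum. So $\pi_*F'$ is stable, and it is fixed by $\otimes L$. It determines $F'$ up to translation, and the $p$ translates are pairwise non-isomorphic because $\pi_*F'$ is simple. Thus $\coprod M_{\gamma'}$ maps $p$-to-one onto the fixed locus.
\end{proof}

We call a rational curve \emph{immersed} if its normalization map is an immersion.

\begin{lemma}\label{lem:unfold}
\begin{enumerate}
\item[(a)] If $\gamma$ is not rational, then $N_\gamma=m_\gamma=0$.
\item[(b)] Let $D\subset C$ be a singular immersed rational curve. There is a double cover as above in which the two lifts of $D$ are immersed and have self-intersection less than $D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
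(a) The stack $K_\gamma$ is empty, and so is $M_\gamma$ if the support is disconnected. Suppose that a component $C_1$ has positive geometric genus. The group $H^1(C,\Z)$ surjects onto $H^1$ of the normalization of $C_1$. Choose $\xi$ with primitive image, and take $p>|\gamma|$. Then $\pi^{-1}(C_1)$ is irreducible of degree $p$ over $C_1$. No cycle pushes forward to $\gamma$, so $m_\gamma=0$.

(b) The curve $D$ has a point with several branches, so $H^1(D,\Z)\neq0$. Choose $\xi$ whose restriction to $D$ is non-zero mod $2$. The two lifts $D',D''$ then meet, and $D'^2=D''^2=D^2-D'\cdot D''$.
\end{proof}

\subsection{Regluing.}
Let $C=C_1\cup\dots\cup C_k$ be a reduced compact curve. On each $C_i$ choose a smooth point of $C$, and coordinates $(x,y)$ centered there with
\[
C=\{y=0\},\qquad \sigma=dx\wedge dy .
\]
After a rescaling $(x,y)\mapsto(\lambda x,y/\lambda)$, the charts contain disjoint closed bidiscs $\{|x|\leq2,\ |y|\leq\epsilon\}$. Let $U$ be the complement in $S$ of all the sets
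\[
\{|x|\leq\tfrac12,\ |y|\leq\epsilon\}\cup\{|x|\leq2,\ |y|=\epsilon\},
\]
and let $V$ be the disjoint union of $k$ bidiscs $\{|x|<2,\ |z|<\epsilon\}$.

Let $B$ be a polydisc, and choose functions
\[
f_i(x,u)=\sum_{j=1}^{J}c_{ij}(u)\,x^{-j},
\]
with $c_{ij}$ holomorphic on $B$ and $c_{ij}(0)=0$. In the $i$th chart, glue $U\times B$ to $V\times B$ by
\[
z=y+f_i(x,u)
\]
wherever $\frac12<|x|<2$ and $|y|,|z|<\epsilon$. The graph of the gluing is closed, so the result is a Hausdorff manifold $\cS$ over $B$. The fibers are symplectic because $dx\wedge dz=dx\wedge dy$ for fixed $u$, and $S_0$ is a neighborhood of $C$ in $S$. We call $\cS$ a \emph{regluing along $C$}. For a cycle $\gamma=\sum b_iC_i$, where some $b_i$ may be zero, put
\[
P_\gamma(u)=\sum_i b_i\,c_{i1}(u).
\]

The next lemma says that $P_\gamma$ is the only obstruction to deforming a stable sheaf. It is a local form of semiregularity, and we prove it at the end of the section.

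\begin{lemma}\label{lem:period}
Let $\gamma$ be a cycle supported in $C$.
\begin{enumerate}
\item[(a)] The pullback of $P_\gamma$ to the local ring $\O_{\cD,\gamma}$ is zero.
\item[(b)] If $P_\gamma$ vanishes identically on $B$, then $\cM\to B$ is smooth at every point of $M_\gamma$.
\end{enumerate}
\end{lemma}

Now let $B=\Delta$ be a disc. The germ at $\gamma$ of the set of rational cycles is finite over $\Delta$. For small $u\neq0$, let $\Lambda_u(\gamma)$ be its fiber. This is the finite set of rational cycles in $S_u$ \emph{near} $\gamma$; they tend to $\gamma$ as $u\to0$. Addition of cycles is continuous, and intersection numbers are locally constant. Addition is also proper, by Bishop's compactness theorem. So for small $u$, if $\gamma'\in\Lambda_u(\gamma)$ is a sum of cycles $\delta_j'$, then the $\delta_j'$ are near cycles $\delta_j$ with sum $\gamma$.

\begin{proposition}\label{prop:conserve}
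Suppose that $P_\gamma$ vanishes identically on $\Delta$. Then for small $u\neq0$,
\[
N_\gamma=\sum_{\gamma'\in\Lambda_u(\gamma)}N_{\gamma'},\qquad m_\gamma=\sum_{\gamma'\in\Lambda_u(\gamma)}m_{\gamma'} .
\]
Every $\gamma'\in\Lambda_u(\gamma)$ has $|\gamma'|\leq|\gamma|$. If equality holds, then each component of $\gamma'$ is near a component of $\gamma$, and $P_{C_i}(u)=0$ for every component $C_i$ of $\gamma$.
\end{proposition}

\begin{proof}
Let $C_1$ be a component of $\gamma$. Add a term $s/x$ to $f_1$, where $s$ is a new parameter. The resulting two parameter regluing has $P_\gamma=b_1s$. Regard it as a family of threefolds $X_u\supset S_u$. Stable maps to $X_u$, also in families, lie in fibers of $s$. By Lemma~\ref{lem:period}(a), those with cycle near $\gamma$ lie scheme theoretically in $s=0$. Hence the part of $\cK$ near $\gamma$, which is proper over $\Delta$, is an open substack of the relative space of stable maps to the $X_u$.

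The normal bundle of $S_u$ in $X_u$ is trivial and the domains have genus zero. So the virtual tangent complexes for $S_u$ and $X_u$ differ in $K$-theory by a trivial line bundle. By \eqref{eq:Siebert}, the virtual class of $X_u$ has degree $N_{\gamma'}$ on $K_{\gamma'}$, and the same holds for $\gamma$ at $u=0$. Deformation invariance of the virtual class gives the first identity.

Let $h:\cM\to\cD$ be the support map, and let $\psi$ denote nearby cycles for the function $u$. By Lemma~\ref{lem:period}(b), $\psi\Q=\Q$ along $M_\gamma$. Since $h$ is proper, the stalk of $\psi Rh_*\Q$ at $\gamma$ is $R\Gamma(M_\gamma,\Q)$. Thus $m_\gamma$ is the integral, with respect to Euler characteristic, of the function $\gamma'\mapsto m_{\gamma'}$ over the Milnor fiber of $\cD\to\Delta$ at $\gamma$. By Lemma~\ref{lem:unfold}(a) this function is supported on $\Lambda_u(\gamma)$. The second identity follows.

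Finally, write $\gamma'$ as a sum of $|\gamma'|$ irreducible curves. They are near cycles $\delta_j$ with sum $\gamma$, so $|\gamma'|\leq|\gamma|$. In case of equality the $\delta_j$ are the components of $\gamma$, with repetition. Lemma~\ref{lem:period}(a) gives $P_{\delta_j}(u)=0$.
\end{proof}

\begin{lemma}\label{lem:immerse}
Let $D$ be a rational component of $C$. There is a regluing over a disc, with all $P_{C_i}=0$, such that for small $u\neq0$ the set $\Lambda_u(D)$ is non-empty and consists of immersed rational curves.
\end{lemma}

\begin{proof}
Let $\nu:\P^1\to D$ be the normalization. It is the only point of $K_D$. Use $f=\sum_{j=1}^Ju_jx^{-j}$ on $D$ and $f=0$ on the other components. The sequence
\[
0\to\nu^*T_S\to\nu^*T_{\cS}\to\O^J\to0
\]
has a connecting map $\C^J\to H^1(\nu^*T_S)$, whose image is spanned by the classes of the polar parts $x^{-j}\partial_y$. For large $J\geq2$, the target is spanned by these and the classes of $x^{-j}\partial_x$. The latter come from $H^1(T_{\P^1})=0$. So $H^1(\nu^*T_{\cS})=0$.

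Therefore $\cK$, which is also the space of stable maps to the total space $\cS$, is smooth of dimension $J-1$ at $\nu$. By Lemma~\ref{lem:period}(a), its germ at $\nu$ maps to the hyperplane $u_1=0$. This map is finite, since $\nu$ is isolated in its fiber. A finite map between smooth germs of the same dimension is surjective, and is \'etale outside a proper analytic subset of the target. Restrict to a line through $0$ not contained in that subset.

For $u\neq0$, each map $\nu'$ near $\nu$ is then a reduced isolated point of the space of stable maps to $S_u$. Its tangent space $H^0(\operatorname{coker}d\nu')$ vanishes. So $\operatorname{coker}d\nu'$ has no torsion, and $\nu'$ is an immersion. It is birational onto its image, since a cycle near $D$ has height one.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:local}.}
We begin with the one case that has to be computed.

\begin{lemma}\label{lem:base}
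If $E$ is a smooth rational curve, then $N_{hE}=1/h^3$, $m_E=1$, and $m_{hE}=0$ for $h>1$.
\end{lemma}

\begin{proof}
Let $X$ be the threefold obtained by regluing with $f=s/x$. As in the proof of Proposition~\ref{prop:conserve}, $N_{hE}$ is the contribution of the degree $h$ covers of $E$ to the invariants of $X$. The normal bundle of $E$ in $X$ is an extension of $\O$ by $\Omega_E$ with non-zero class $\pm dx/x$. So it is $\O(-1)^{\oplus2}$, and the Aspinwall-Morrison formula gives $1/h^3$, as in \cite{BG}.

Let $F$ be stable with cycle $hE$, and let $G\subsetneq F$ be the image of $F(-E)\to F$. If $G\neq0$, then $G(E)$ is a non-zero quotient of $F$. Hence $\chi(G)\geq\chi(G(E))\geq1$, contradicting stability. So $F$ is a simple vector bundle on $E$ with $\chi=1$, that is, $F=\O_E$.
\end{proof}

Put
\[
Z_\gamma=N_\gamma-\sum_{d\mid\gamma}d^{-3}m_{\gamma/d}.
\]
A cycle $d\delta'$ pushes forward to $\gamma$ exactly when $d\mid\gamma$ and $\delta'$ pushes forward to $\gamma/d$. Likewise, $d\delta'$ is near $\gamma$ exactly when $d\mid\gamma$ and $\delta'$ is near $\gamma/d$. Also $P_{\gamma/d}=P_\gamma/d$. So $Z$ satisfies the identities of Lemma~\ref{lem:cover} and Proposition~\ref{prop:conserve}.

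Call $\gamma$ \emph{good} if $Z_\gamma=0$ and $m_\gamma\geq0$. Then $\gamma$ is good whenever all the cycles $\gamma'$ on the right side of one of these identities are good. Cycles which are not rational are good by Lemma~\ref{lem:unfold}(a). We show that a rational cycle $\gamma$ is good by induction on $h=|\gamma|$, for all symplectic surfaces at once.

\emph{Step 1: $\gamma=\sum b_iC_i$ has at least two components.} Choose numbers $c_i$, not all zero, with $\sum b_ic_i=0$, and reglue with $f_i=c_iu/x$. By Proposition~\ref{prop:conserve}, every cycle in $\Lambda_u(\gamma)$ has height less than $h$. So $\gamma$ is good.

\emph{Step 2: $\gamma=hD$ with $D$ immersed.} We use a second induction, on $D^2$. If $D$ is smooth, Lemma~\ref{lem:base} applies. Otherwise take the double cover of Lemma~\ref{lem:unfold}(b). The cycles over $\gamma$ are $aD'+(h-a)D''$. They are good by Step~1 if $0<a<h$, and by the second induction if $a=0$ or $a=h$.

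\emph{Step 3: $\gamma=hD$ with $D$ arbitrary.} Use the regluing of Lemma~\ref{lem:immerse}. A cycle in $\Lambda_u(\gamma)$ either has height less than $h$, or has height $h$ and several components, or equals $hD'$ with $D'$ immersed. It is good in each case.

This proves Theorem~\ref{thm:local}, given Lemma~\ref{lem:period}.\qed

\subsection{The proof of Lemma~\ref{lem:period}.}
Let $C_V\subset C$ be the union of the closed discs $|x|\leq1$, let $C_U$ be the closure of its complement, and let $\Gamma=C_U\cap C_V$. We work with germs in $S$ along these compact sets. Each has a basis of Stein neighborhoods, since a Stein subvariety has Stein neighborhoods \cite{Siu}. Each has the homotopy type of a graph. So Theorems A and B hold for these germs, and vector bundles on them are trivial.

For a meromorphic germ $\tau$ along $\Gamma$ with poles only on $C$, put
\[
\res\tau=\sum_{i=1}^k\frac1{2\pi\sqrt{-1}}\oint_{|x|=1}\left(\Res_{y=0}\tau\,dy\right)dx ,
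\]
where the $i$th term is computed in the $i$th chart. This vanishes if $\tau$ is holomorphic, or if it extends along $C_V$ with poles only on $C$. It also vanishes if $\tau$ extends in this way along $C_U$. Indeed, up to a constant, $\res\tau$ is the integral of the closed form $\tau\sigma$ over the union of the tori $\{|x|=1,\ |y|=\rho\}$. This union bounds the part over $C_U$ of the boundary of a thin regular neighborhood of $C$.

Let $(A,\mathfrak m)$ be an Artin local $\C$-algebra with a map $\operatorname{Spec}A\to(B,0)$. Let $h_U$ and $h_V$ be $A$-valued holomorphic germs along $C_U$ and $C_V$ which reduce mod $\mathfrak m$ to equations of $\gamma$. Along $\Gamma$ we compare them by substituting $z=y+f_i$. Let $g$ be a unit along $\Gamma$ with $h_V\equiv gh_U$ mod $\mathfrak m$. We claim that
\begin{equation}\label{eq:residue}
\res\log\frac{h_V}{gh_U}=P_\gamma\quad\text{in }A .
\end{equation}
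The logarithm is a finite sum because $\mathfrak m$ is nilpotent.

By Weierstrass preparation, in the $i$th chart $h_U$ and $h_V$ are units times
\[
y^{b_i}+a_i(x)y^{b_i-1}+\cdots\qquad\text{and}\qquad z^{b_i}+a_i'(x)z^{b_i-1}+\cdots .
\]
The lower coefficients take values in $\mathfrak m$, and $a_i'$ is holomorphic on the disc. (If $b_i=0$, put $a_i=a_i'=0$.) The residue in $y$ of the logarithm is therefore $a_i'+b_if_i-a_i$. The terms $a_i'$ contribute zero, and the terms $b_if_i$ contribute $P_\gamma$. The terms $a_i$ contribute $-\res\log(h_U/h_0)$, where $h_0$ is the reduction of $h_U$. This is zero, because $\log(h_U/h_0)$ extends along $C_U$. So \eqref{eq:residue} holds.

A relative divisor over $A$ deforming $\gamma$ has equations with $h_V=gh_U$, so $P_\gamma=0$ in $A$. Applying this to the Artin quotients of $\O_{\cD,\gamma}$ proves (a).

For (b), let $A'\to A$ be a small extension over $(B,0)$ with kernel $I$. Let $F_A$ be a flat deformation over $A$ of $F\in M_\gamma$. We must lift it to $A'$. Along $C_U$ and $C_V$, the sheaf $F_A$ is the cokernel of square matrices $\phi_U$ and $\phi_V$. After adding identity blocks, the two resolutions are isomorphic along $\Gamma$, by Schanuel's lemma. So $F_A$ is glued by invertible matrices $g_0,g_1$ with $\phi_Vg_1=g_0\phi_U$.

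Lift the four matrices to $A'$ arbitrarily. The error
\[
\eta=g_0^{-1}\phi_Vg_1-\phi_U
\]
has entries with values in $I$. If $\eta=0$, the cokernels glue to a flat lift. Let $\phi$ be the reduction of $\phi_U$ modulo the maximal ideal. The sheaf $\sExt^1(F,F)$ consists of matrices modulo those of the form $a\phi+\phi a'$. Changing the four lifts changes $\eta$ by arbitrary matrices of this form, and by arbitrary matrices coming from $C_U$ and $C_V$. By Mayer-Vietoris, it suffices to show that the class
\[
[\eta]\in H^1(\sExt^1(F,F))\otimes I
\]
is zero.

We first show that $H^1(\sExt^1(F,F))$ is one dimensional. Regard $\gamma$ as a projective Gorenstein curve, and put $F^\vee=\sExt^1(F,\O_S)\cong\mathcal{H}om(F,\omega_\gamma)$. Then $\sExt^1(F,F)=F\otimes F^\vee$ and $F^{\vee\vee}=F$. Serre duality on $\gamma$ gives
\[
H^1(\sExt^1(F,F))^*=\Hom(F\otimes F^\vee,\omega_\gamma)=\Hom(F,F)=\C .
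\]

By the vanishing properties of $\res$, the rule $\zeta\mapsto\res\tr(\phi^{-1}\zeta)$ defines a functional on this line. It is non-zero. Indeed, in a chart with $b_i>0$ some entry of $\phi^{-1}$ has a pole along $y=0$, say of order $n\geq1$. Then $x^jy^{n-1}$ times a matrix unit has non-zero value for a suitable $j\in\Z$.

Finally, taking determinants gives
\[
\frac{\det\phi_V\,\det g_1}{\det g_0\,\det\phi_U}=1+\tr(\phi^{-1}\eta).
\]
By \eqref{eq:residue} over $A'$, we get $\res\tr(\phi^{-1}\eta)=P_\gamma=0$. So $[\eta]=0$.\qed

\section{Proof of the main theorem}\label{sec:main}

We now deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:local} and Theorem~\ref{thm:roots}. The latter is proved in section~\ref{sec:roots}, using only section~\ref{sec:GW}.

The genus zero stable maps to $Y$ of bounded degree form a stack of finite type. It is the disjoint union of the open substacks $K_\gamma$. So there are finitely many rational cycles of bounded degree, and the moduli spaces in non-zero degree are compact. In particular the sums in Theorem~\ref{thm:main} make sense in the Novikov ring.

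Equivariantly, $T_Y\cong\Omega_Y\otimes\det T_Y$. The quotient $V_1/V_1'$ therefore has first Chern class $\hbar$, and in non-zero degree the virtual class is $\hbar$ times the reduced class. This gives $v\star w=v\cup w+\hbar\,v*w$.

Let $\gamma=\sum b_iC_i$ be a rational cycle with support $C$. Consider the part of the space of 3-pointed maps which lies over $K_\gamma$. Its reduced class has complex dimension three, and its evaluation map lands in $C\times C\times C$. In this top dimension, both the ordinary and the equivariant Borel-Moore homology of $C\times C\times C$ have the components $C_i\times C_j\times C_l$ as a basis. So the push-forward of the reduced class can be computed non-equivariantly. By the divisor axiom, the coefficient of $C_i\times C_j\times C_l$ is $b_ib_jb_lN_\gamma$. The push-forward is thus $N_\gamma\,\gamma\times\gamma\times\gamma$, and Theorem~\ref{thm:local} gives
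\begin{align*}
v*w&=\sum_\gamma N_\gamma\,(v\cdot\gamma)(w\cdot\gamma)\,q^\gamma\gamma\\
&=\sum_\beta\sum_{d\geq1}\frac{m_\beta}{d^3}\,(v\cdot d\beta)(w\cdot d\beta)\,q^{d\beta}\,d\beta\\
&=\sum_\beta m_\beta\,(v\cdot\beta)(w\cdot\beta)\frac{q^\beta}{1-q^\beta}\,\beta .
\end{align*}
Here $\beta$ runs over all cycles. By Theorem~\ref{thm:roots}, $m_\beta$ is zero outside $R^+$, positive on $R^+$, and equal to $1$ on real roots.\qed

\section{The weights for arbitrary root systems}\label{sec:roots}

In this section $S$ is any symplectic surface, and we prove Theorem~\ref{thm:roots}. We put $m_\gamma=0$ if $\gamma$ is not effective.

\subsection{Reflections.}
The next proof uses a stratification by Grassmannian bundles of the kind familiar from Nakajima \cite{Nakajima} and Markman \cite{Markman}.

\begin{lemma}\label{lem:reflect}
If $E$ is a smooth rational curve and the cycle $\gamma$ is not a multiple of $E$, then $m_{s_E\gamma}=m_\gamma$.
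\end{lemma}

\begin{proof}
Put $\Theta=\O_E(-1)$, so that $\chi(\Theta)=0$ and $\Ext^1(\Theta,\Theta)=0$. Let $F$ be stable with cycle in $\gamma+\Z E$. Non-zero quotients of $F$ have $\chi\geq1$, so $\Hom(F,\Theta)=0$.

The image of the evaluation map $\Hom(\Theta,F)\otimes\Theta\to F$ is a sum of line bundles on $E$ of degree at least $-1$. It is a proper subsheaf, so it has $\chi\leq0$ and all these degrees are $-1$. The kernel is then a sum of copies of $\Theta$, hence zero. We obtain
\[
0\to\Theta^{\oplus a}\to F\to F_0\to0 ,
\]
where $F_0$ is stable and $\Hom(\Theta,F_0)=0$. Let $\gamma_0$ be the cycle of $F_0$. By Serre duality and Riemann-Roch, $\Ext^1(F_0,\Theta)$ has dimension $\gamma_0\cdot E$. Since $\Hom(F,\Theta)=0$, the extension determines an $a$-dimensional subspace of it.

Conversely, such an $F_0$ and such a subspace define an extension $F$ with $\Hom(F,\Theta)=0$. We check that $F$ is stable. If $G\subset F$ has $\chi(G)\geq1$, then $G$ surjects onto $F_0$ and $\chi(G\cap\Theta^{\oplus a})=0$. So $F/G$ is a sum of copies of $\Theta$, and $G=F$.

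Let $M_{\gamma_0}^\circ\subset M_{\gamma_0}$ be the locus where $\Hom(\Theta,F_0)=0$. For every $\delta\in\gamma+\Z E$ we have shown that
\[
m_\delta=\sum_{\substack{\delta=\gamma_0+aE\\ 0\leq a\leq\gamma_0\cdot E}}\binom{\gamma_0\cdot E}{a}\,e(M^\circ_{\gamma_0}).
\]
Since $s_E(\gamma_0+aE)=\gamma_0+(\gamma_0\cdot E-a)E$, the lemma follows.
\end{proof}

By Lemmas~\ref{lem:base} and~\ref{lem:reflect}, the set $\{\pm\gamma:m_\gamma>0\}$ is $W$-invariant, and so is the function $\pm\gamma\mapsto m_\gamma$ on it. In particular $m=1$ on the positive real roots.

Suppose that $m_\gamma>0$. Then $\gamma$ is rational. If it is neither a smooth rational curve nor fundamental, it meets some component $E$ negatively. This $E$ must be smooth, and $s_E\gamma$ is a cycle of smaller height with $m>0$. By induction on the height,
\begin{equation}\label{eq:easy}
m_\gamma>0\ \Longrightarrow\ \gamma\in R^+ .
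\end{equation}
It remains to prove that $m>0$ on fundamental cycles.

\subsection{Adding a curve.}
Since $m\geq0$, each term on the right side of Lemma~\ref{lem:cover} or Proposition~\ref{prop:conserve} is a lower bound for the left side. For example, Lemmas~\ref{lem:immerse} and~\ref{lem:unfold}(b) lead from any rational curve to a smooth one. So $m_D>0$ for every rational curve $D$.

\begin{lemma}\label{lem:add}
Let $m_\beta>0$, and let $E$ be a rational curve with $\beta\cdot E>0$. Then $m_{\beta+E}>0$.
\end{lemma}

\begin{proof}
We use two moves along the support of $\beta+E$. Each gives a pair $(\beta',E')$ on a new surface which satisfies the hypotheses and has $|\beta'|\leq|\beta|$. For each, $m_{\beta'+E'}>0$ implies $m_{\beta+E}>0$.
\begin{enumerate}
\item[(R)] Take a regluing with $P_\beta=P_E=0$. Since $m_\beta$ and $m_E$ are positive, we can choose $\beta'\in\Lambda_u(\beta)$ with $m_{\beta'}>0$, and $E'\in\Lambda_u(E)$. Then $\beta'+E'\in\Lambda_u(\beta+E)$.
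\item[(C)] Take a double cover, and a cycle $\beta'$ over $\beta$ with $m_{\beta'}>0$. Since $\beta'\cdot\pi^*E=\beta\cdot E$, one of the two lifts $E'$ of $E$ has $\beta'\cdot E'>0$.
\end{enumerate}
By Lemmas~\ref{lem:immerse} and~\ref{lem:unfold}(b), we may assume that $E$ is smooth. Both moves preserve this property. We now use induction on $|\beta|$.

Suppose first that $\beta$ has at least two components other than $E$. Then we can choose $f_i=c_iu/x$ with $P_\beta=P_E=0$ and with $c_i\neq0$ for some component of $\beta$. Move (R) lowers the height, and we are done.

Otherwise $\beta=aE+hD$ with $h>0$ and $D\cdot E>0$. After any move, the new pair is either covered by the induction or the preceding paragraph, or else $\beta'=aE'+hD'$ with $D'$ near $D$ or a lift of $D$. Using Lemmas~\ref{lem:immerse} and~\ref{lem:unfold}(b) again, we may therefore assume that $D$ is smooth. We use a last induction, on $n=D\cdot E$.

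If $n=1$, then $\beta$ is a root in the $A_2$ lattice by \eqref{eq:easy}. As $\beta\cdot E>0$, we have $\beta=D$. Then $\beta+E$ is a real root and $m_{\beta+E}=1$.

Let $n\geq2$, and suppose that $D$ and $E$ meet in at least two points. Then $D\cup E$ has a connected double cover. In it each lift of $D$ meets both lifts of $E$, so move (C) lowers $n$.

Suppose instead that they meet in a single point. Reglue with $f=ux^{-2}$ on $D$ and $f=0$ on $E$, which leaves $E$ unchanged. The proof of Lemma~\ref{lem:immerse} applies to $D$ with $J=2$. The finite map in that proof has reduced central fiber, so it is an isomorphism, and $D$ moves in a smooth family $D_u$. Inside $U$, the derivative of this family at $u=0$ is a normal field on $D$. It extends meromorphically to $D$, and its only pole is a double pole at $x=0$. The normal bundle has degree $-2$, so this field has no zeros.

In a coordinate $\zeta$ on $E$ centered at the intersection point, $D_u\cap E$ is therefore given by an equation $u=c\zeta^n+O(\zeta^{n+1})$ with $c\neq0$. For small $u\neq0$ it consists of $n$ distinct points. So move (R) leads to the previous case.
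\end{proof}

\subsection{The proof of Theorem~\ref{thm:roots}.}
Let $\alpha$ be a fundamental cycle. We adapt the argument of \cite[Lemma~5.3]{Kac1}. Choose a maximal cycle $\beta\leq\alpha$ with $m_\beta>0$, and suppose that $\beta\neq\alpha$. Let $\delta$ be a connected component of $\alpha-\beta$. Write $\beta=\beta_1+\beta_2$, where $\beta_1$ is the part of $\beta$ supported on the components of $\delta$.

By Lemma~\ref{lem:add} and maximality, $\beta\cdot D\leq0$ for each component $D$ of $\delta$. Hence $\delta\cdot D=(\alpha-\beta)\cdot D\geq0$, and
\[
0\geq\delta\cdot\beta=\delta\cdot\beta_1+\delta\cdot\beta_2 ,
\]
where both terms on the right are non-negative. So both vanish, and $\beta_2$ is disjoint from $\delta$. As $\alpha$ is connected, $\delta$ has the same support as $\alpha$, and $\beta\cdot D=0$ for every component $D$ of $\alpha$. By connectedness $\beta$ has full support as well. By Zariski's lemma, the intersection form on the components of $\alpha$ is negative semi-definite with radical $\Q\beta$. Since $\alpha^2\geq0$, the cycle $\alpha$ lies in the radical.

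If the support of $\alpha$ is reducible, its components are smooth and their Cartan matrix is of affine type. For any component $E$, the cycle $\alpha-E$ is a real root \cite[Proposition~6.3]{Kac1}, and $(\alpha-E)\cdot E=2$. Lemma~\ref{lem:add} gives $m_\alpha>0$.

Otherwise $\alpha=nD$ with $D^2=0$. To show that $m_{nD}>0$ we may assume, by Lemma~\ref{lem:immerse}, that $D$ is immersed. Then $D$ has a single node. In a connected cyclic cover of prime degree $p>n$, its preimage is a ring of $p$ smooth rational curves. A chain of $n$ of them is a real root lying over $\alpha$. Lemma~\ref{lem:cover} gives $m_\alpha>0$.

Both cases contradict the maximality of $\beta$. So $\beta=\alpha$, and Theorem~\ref{thm:roots} is proved.\qed

\section{Two families of examples}\label{sec:examples}

\subsection{K3 surfaces.}
Let $Y$ be a projective K3 surface. Define $G_n$ by
\[
\sum_n G_nq^n=q^{-1}\prod_{j\geq1}(1-q^j)^{-24}.
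\]
For a divisor class $A$ of positive degree, the moduli space of stable sheaves with Mukai vector $(0,A,1)$ is empty if $A^2<-2$. Otherwise it is deformation equivalent to the Hilbert scheme of $A^2/2+1$ points on $Y$ \cite{Yoshioka1,Yoshioka2}. By G\"ottsche's formula its Euler characteristic is $G_{A^2/2}$. Fibering it over the linear system of $A$ gives $\sum_{[\gamma]=A}m_\gamma=G_{A^2/2}$. Summing Theorem~\ref{thm:local} over the cycles in class $A$ now yields
\[
\int_{[\Mbar_{0,0}(Y,A)]^{\red}}1=\sum_{d\mid A}\frac1{d^3}\,G_{A^2/2d^2}.
\]
This is the theorem of \cite{KMPS}, obtained here without mirror symmetry. Theorems~\ref{thm:local} and~\ref{thm:roots} refine it by saying which cycles contribute, and how much.

\subsection{Star-shaped diagrams.}
Fix distinct points $p_1,\dots,p_k\in\P^1$ and integers $a_i\geq2$. The total space of $\Omega_{\P^1}(\sum p_i)$ has a 2-form with no zeros and with simple poles along the fibers over the $p_i$. For each $i$, blow up $a_i$ times the origin of the successive proper transforms of this fiber, and then delete the last proper transform. The result $Y$ is symplectic. Scaling the fibers gives a $\C^*$-action with compact fixed locus, and $\hbar$ is the weight of a fiber.

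The rational curves are invariant. So they are the zero section $E_0$ and $k$ chains, of lengths $a_i-1$, attached to it. Every star-shaped Dynkin diagram arises, whether of finite, affine or indefinite type. Curve counts on these surfaces are related to parabolic Higgs bundles in the physical analysis of \cite{CDDP}.

Here associativity makes the weights in Theorem~\ref{thm:main} computable. Let $E_i$ be the curve of the $i$th chain which meets $E_0$. Fix $i$, and let $r$ and $b$ be the coefficients of $E_0$ and $E_i$ in a cycle $\gamma$. Let $v$ be the class of a fiber. Let $w$ be the pullback of the proper transform of the fiber over $p_i$ after the first blowup. That transform is an affine line with normal weight $-\hbar$, so
\[
v\cdot\gamma=r,\qquad w\cdot\gamma=b,\qquad v\cup v=v\cup w=0,\qquad w\cup w=-\hbar w .
\]
The coefficient of $q^\gamma$ in $\int_Y(v\star v)\cup(w\star w)=\int_Y(v\star w)\cup(v\star w)$ gives
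\[
r^2b\,N_\gamma=\frac12\sum_{\gamma'+\gamma''=\gamma}(\gamma'\cdot\gamma'')\,(r'b''-r''b')^2\,N_{\gamma'}N_{\gamma''}.
\]
A connected cycle with $rb=0$ for every $i$ is supported on $E_0$ or on one chain, where all roots are real. The recursion therefore determines every $N_\gamma$, and Theorem~\ref{thm:local} then determines every $m_\gamma$.

For example, let $n_k$ be the invariant of $2E_0+E_1+\dots+E_k$. The recursion reads $n_k=2n_{k-1}+2^{k-3}(k-2)$, with $n_0=1/8$. So for $k\geq1$,
\[
m_{2E_0+E_1+\dots+E_k}=2^{k-4}(k-1)(k-2).
\]
This is $0$ for $k=1,2$, where the cycle is not a root. It is $1$ for the highest root of $D_4$, and $6$ for the null root of affine $D_4$.

\end{document}
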